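\documentclass[reqno, 11pt]{amsart}
\usepackage{amssymb, amsmath, amsthm, mathrsfs}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\P{{\mathbb P}}
\def\eps{\varepsilon}
\def\one{{\bf 1}}

\begin{document}

\title[Unbounded contours of the Brownian sheet]
{Unbounded contours of the Brownian sheet and of Gaussian random fields
with product covariance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide whether the contours of the Brownian sheet are bounded, a question
that goes back to Kendall (1980). With two parameters, every contour at every
level is compact. With three or more parameters, every level has an unbounded
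contour. The same holds for fractional Brownian sheets with a common Hurst index
$\alpha$. The main step is a percolation theorem for a class of rough stationary
Gaussian fields: the critical level in a slab of thickness $\delta$ is
$\delta^{\alpha+o(1)}$, and in particular it is positive.
\end{abstract}

\maketitle

\section{Introduction}

Let $N\ge2$ and $0<\alpha<1$, and let $v=\{v(\tau):\tau\in(0,\infty)^N\}$ be the
real-valued, continuous, centered Gaussian field with covariance
\begin{equation}\label{cov}
\E[v(\tau)v(\tau')]=\prod_{j=1}^N\tfrac12
\big(|\tau_j|^{2\alpha}+|\tau_j'|^{2\alpha}-|\tau_j-\tau_j'|^{2\alpha}\big).
\end{equation}
This is a fractional Brownian sheet, and it is the Brownian sheet when
$\alpha=1/2$. A \emph{contour} of $v$ is a connected component of one of its
level sets. Our aim is to decide whether the contours are bounded. They are when
$N=2$, and they are not when $N\ge3$. We deduce both statements from results on a
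class of stationary fields that contains the Lamperti transforms of all these
sheets.

Contours of multiparameter Brownian processes were first studied by Kendall
\cite{K80}. He proved that all contours of L\'evy's Brownian motion are bounded.
For the Brownian sheet he obtained a partial result, on the zero contour near the
boundary of the parameter set. Later work has described the local structure of
the level sets in great detail: see Dalang and Walsh \cite{DW93} for their
geography, Dalang and Mountford \cite{DM17} for the dimension of the boundary of a
bubble, and Lee \cite{Lee} for their Hausdorff measure. As far as we know, the
question of boundedness has remained open.

Much more is known for smooth stationary fields. In the plane, under positive
correlations and mild further conditions, the level lines are bounded
\cite{A96, BG17} and the critical level for percolation is zero
\cite{RV20, MV20}. In three or more dimensions, Duminil-Copin, Rivera, Rodriguez
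and Vanneuville \cite{DRRV} proved that the Bargmann--Fock field, and other smooth
fields with positive and rapidly decaying correlations, have an unbounded nodal
hypersurface. These theorems require differentiable sample functions, so they do
not apply to the fractal level sets considered here.

One step of our method resembles the main idea of \cite{Lee}. Near a point, a sheet behaves
like a sum of one-parameter processes, one for each coordinate. Each of them
splits into nearly independent pieces on widely separated scales, a device due to
Talagrand \cite{T95}. In \cite{Lee} this is used to find a scale at which the
oscillation is unusually small. We use such scales in the third coordinate, to find a
nearby parallel plane on which the field is larger over a whole square. A path
that is barely blocked in one plane can then pass the obstacle in another. To
change planes, the path has to reach a point where the field is well above the
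level. We show that such points are always within reach (Proposition
\ref{prop:thin}). This rests on the other ingredient of \cite{Lee}, sectorial
local nondeterminism, in the following form: a thin strip parallel to an axis
carries a fresh Gaussian variable that moves the field along its whole length.

The general plan of letting an extra dimension pay for a small change of parameter
in the plane comes from \cite{CR85, AG91, DRRV}. Section 3 adapts arguments of
\cite{MV20, DeM23} to rough fields. The exchange of random defects for a shift of
level in Lemma \ref{lem:Z} is in the spirit of \cite{S22}.

Let $W$ be a white noise on $\R^N$. We study a continuous version of the
stationary field
\begin{equation}\label{X}
X(x)=\int_{\R^N}\prod_{j=1}^N q(x_j-y_j)\,W(dy),\qquad x\in\R^N,
\end{equation}
under the following assumption, which is in force throughout.

\begin{assumption}\label{a1}
The Borel function $q:\R\to[0,\infty)$ vanishes on $(-\infty,0]$ and satisfies
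$\int q^2=1$. There are constants $0<\alpha<1$ and $0<c_0<\infty$ such that:
\begin{enumerate}
\item[(a)] $q(y)\ge c_0^{-1}y^{\alpha-1/2}$ for $0<y\le1$, and
$q(y)\le c_0e^{-y/c_0}$ for $y\ge1$.
\item[(b)] The function $D(t)=\int(q(y+t)-q(y))^2dy$ satisfies, for
$0<t/2\le t'\le t\le1$,
\[ D(t)\le c_0t^{2\alpha},\qquad |D(t)-D(t')|\le c_0t^{2\alpha-1}(t-t'). \]
\end{enumerate}
\end{assumption}

The lower bound in (a) is a one-sided form of sectorial local nondeterminism. It
gives
\begin{equation}\label{Dlow}
D(t)\ge\int_0^tq^2\ge c\,t^{2\alpha},\qquad 0<t\le1.
\end{equation}
Write $\Sigma_\delta=\R^2\times[0,\delta]$, and regard it as the subset
$\Sigma_\delta\times\{0\}^{N-3}$ of $\R^N$ when $N>3$. Our first result concerns
percolation in this slab.

\begin{theorem}\label{thm1}
Let $N=3$. There are a constant $K$ and a positive function
$\ell(\delta)=\delta^{\alpha+o(1)}$, $\delta\to0$, such that for every
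sufficiently small $\delta>0$ the following statements hold a.s.
\begin{enumerate}
\item[(a)] There is a continuous path $\pi:\R\to\Sigma_\delta$ along which
$X>\ell(\delta)$, such that $\pi_1(u)$ and $\pi_2(u)$ both tend to $+\infty$ as
$u\to+\infty$ and both tend to $-\infty$ as $u\to-\infty$.
\item[(b)] All components of $\{X>K\delta^\alpha\log(1/\delta)\}\cap\Sigma_\delta$
are bounded.
\end{enumerate}
\end{theorem}

Thus the critical level of every slab is positive, however thin the slab, and it
vanishes with exponent $\alpha$. For level sets we obtain a dichotomy.

\begin{theorem}\label{thm2}
\begin{enumerate}
\item[(a)] If $N=2$, then a.s.\ every compact set is surrounded by a circuit in
$\{X>0\}$ and by a circuit in $\{X<0\}$. In particular, all components of all
level sets of $X$ are compact.
\item[(b)] If $N\ge3$ and $\delta>0$, then there is $\ell_0>0$ such that a.s.,
for all $|\ell|\le\ell_0$, the set $\{X=\ell\}\cap\Sigma_\delta$ has an unbounded
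component.
\end{enumerate}
\end{theorem}

Part (b) is the counterpart for rough fields of the main theorem of \cite{DRRV}.
For sheets, the conclusion covers all levels.

\begin{theorem}\label{thm3}
Let $v$ have covariance \eqref{cov}.
\begin{enumerate}
\item[(a)] If $N=2$, then a.s.\ every contour of $v$ is a compact subset of
$(0,\infty)^2$. If $v$ is extended by zero to the two half-axes, then their union
is a component of the zero set.
\item[(b)] If $N\ge3$, then a.s., for every $\lambda\in\R$, there is an unbounded
contour at level $\lambda$. At level $0$ there is an unbounded contour whose
closure meets the boundary of $(0,\infty)^N$.
\end{enumerate}
\end{theorem}

For $N\ge3$ the Brownian sheet therefore behaves differently from L\'evy's
Brownian motion.

Section 2 collects the known results that we use and proves a renormalization
lemma. Sections 3 and 4 contain the two planar estimates, on crossings and on
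heights. Theorems \ref{thm1} and \ref{thm2} are proved in Sections 5 and 6.
In Section 7 we check Assumption \ref{a1} for the sheets and prove Theorem
\ref{thm3}. The letters $c$ and $C$ stand for positive finite constants that
depend only on $q$ and may change from line to line.

\section{Preliminaries}

We write $|\cdot|$ for the maximum norm and $Q(x,r)=\{y\in\R^2:|y-x|\le r\}$. A
\emph{circuit} is a closed curve. It \emph{surrounds} a set if it avoids the set
and has nonzero winding number about each of its points. A set \emph{crosses} a
rectangle \emph{lengthwise} if it contains a path in the rectangle that joins the
two short sides.

In Sections 2--5 we take $N=3$ and write points as $(x,t)\in\R^2\times\R$. For
$R\in\{2,3,\dots,\infty\}$, put
\[ q_R=q\one_{[0,R]},\qquad p_R(x)=q_R(x_1)q_R(x_2),\qquad m_R=\int p_R\in[c,C]. \]
For $e\in L^2(\R)$, define
\[ G_e(x)=\int p_R(x-y)e(u)\,W(dy,du),\qquad x\in\R^2. \]
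With $\zeta_t=q(t-\cdot)$, set
\[ X^R(x,t)=G_{\zeta_t}(x),\qquad f=X^R(\cdot,0). \]
Thus $X^\infty=X$, and $\|\zeta_t-\zeta_{t'}\|^2=D(|t-t'|)$. For orthonormal
$e_0,e_1,\dots$, the fields $G_{e_i}$ are independent copies of $f$. We always use
continuous versions.

We have $f=p_R*w$ for a planar white noise $w$. The covariance of $f$ is
nonnegative and has the form $k_R(x_1)k_R(x_2)$ with $k_R$ even. Hence the law of
$f$ is invariant under translations, under the symmetries of the square, and under
$f\mapsto-f$. The restrictions of $f$ to sets at distance greater than $R$ are
independent. The Cameron--Martin formula states that
\begin{equation}\label{CM}
\P\{f+p_R*\chi\in A\}=\E\big[\one_A(f)\,e^{w(\chi)-\|\chi\|^2/2}\big],
\qquad\chi\in L^2(\R^2).
\end{equation}
If $V_1,\dots,V_n$ are rectangles with disjoint interiors and areas $|V_i|$, then
\begin{equation}\label{split}
f=f^\circ+\sum_{i=1}^n\xi_ig_i,\qquad \xi_i=|V_i|^{-1/2}w(V_i),\qquad
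g_i=|V_i|^{-1/2}p_R*\one_{V_i}\ge0,
\end{equation}
where the $\xi_i$ are independent standard normal variables, independent of
$f^\circ$. For $R<\infty$, the closed squares of the grid $R\Z^2$ are called
\emph{cells}.

\begin{lemma}\label{lem:reg}
Let $\gamma=\frac12\min\{\alpha,\frac12\}$. Uniformly in $R$ and $0<\delta\le1$,
each of the following random variables exceeds $u$ with probability at most
$Ce^{-cu^2}$:
\begin{enumerate}
\item[(a)] $\sup_{Q(0,2)}|f|$, and the $\gamma$-H\"older seminorm of $f$ on
$Q(0,2)$;
\item[(b)] $\delta^{-\alpha}\sup\{|X^R(x,t)-f(x)|:x\in Q(0,2),\,0\le t\le\delta\}$;
\item[(c)] $e^{cR}\sup_{Q(0,2)\times[0,1]}|X-X^R|$, where $R<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $0<t\le1$ we have
$\|q_R(\cdot+t)-q_R\|\le D(t)^{1/2}+c_0t^{1/2}\le Ct^{2\gamma}$. So the increments
of $X^R$ are H\"older continuous of order $2\gamma$ in $L^2(\P)$, uniformly in
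$R$. By Assumption \ref{a1}(b), the same is true of
$(x,u)\mapsto\delta^{-\alpha}G_{\zeta_{\delta u}-\zeta_0}(x)$, $0\le u\le1$, which
also has bounded variance. The field $X-X^R$ has standard deviation at most
$Ce^{-cR}$. Taking a geometric mean of the two bounds, its increment between $z$
and $z'$ has $L^2$-norm at most $Ce^{-cR/2}|z-z'|^\gamma$. In each case
Kolmogorov's continuity theorem bounds the expectation, and Borell's inequality
\cite{L96} gives the tail.
\end{proof}

We quote five known results. The first is Theorem 1 of K\"ohler-Schindler and
Tassion \cite{KT23}, for aspect ratio $3$.

\begin{lemma}\label{lem:KT}
There is an increasing homeomorphism $\psi$ of $[0,1]$ with the following
property. For every positively associated bond percolation on $\Z^2$ that is
invariant under the symmetries of $\Z^2$, and every $n\ge1$, if
$[-n,n]\times[-3n,3n]$ is crossed from left to right with probability $p$, then
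$[-3n,3n]\times[-n,n]$ is crossed from left to right with probability at least
$\psi(p)$.
\end{lemma}

The second is the OSSS inequality \cite{OSSS}; see \cite{DRT19} for general
product spaces.

\begin{lemma}\label{lem:OSSS}
Let $A$ be an event that depends on independent random elements $Y_1,\dots,Y_n$.
Suppose that a randomized algorithm determines $A$ by reading them one at a time,
and reads each $Y_i$ with probability at most $\rho$. Put
$P_i=\P(A\,|\,Y_j,\,j\ne i)$. Then
\[ \P(A)(1-\P(A))\le2\rho\sum_{i=1}^n\E[P_i(1-P_i)]. \]
\end{lemma}

The third is the Gaussian isoperimetric inequality; see \cite{L96}. Here $\Phi$ is
the standard normal distribution function.

\begin{lemma}\label{lem:iso}
Let $Y$ be a centered Gaussian element of a separable Banach space, and let
$\mathscr K$ be the unit ball of its Cameron--Martin space. For Borel $A$ and
$\eps>0$,
\[ \P\{Y\in A+\eps\mathscr K\}\ge\Phi\big(\Phi^{-1}(\P\{Y\in A\})+\eps\big). \]
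\end{lemma}

The fourth is due to Liggett, Schonmann and Stacey \cite{LSS}.

\begin{lemma}\label{lem:LSS}
For every $k$ there is $p<1$ such that every $k$-dependent $\{0,1\}$-valued field
on $\Z^2$ with all means at least $p$ stochastically dominates independent
Bernoulli$(1/2)$ variables.
\end{lemma}

The last is topological. Part (a) follows from the Hex theorem \cite{G79} on a
fine mesh. Part (b) holds because convex sets are locally connected and
unicoherent \cite[\S57]{Ku68}.

\begin{lemma}\label{lem:top}
\begin{enumerate}
\item[(a)] If two open sets cover a rectangle, then the first contains a
left-right crossing of it or the second contains a bottom-top crossing.
\item[(b)] If a relatively closed subset of a convex set separates two points of
that convex set, then so does one of its components.
\end{enumerate}
\end{lemma}

The next lemma passes from one large scale to the whole plane and removes the
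truncation. For an integer $L$, let $R=\lceil(\log L)^2\rceil$. Suppose that for
each site $\nu\in\Z^2$ we are given an event $F_\nu$ determined by the restriction
of $W$ to $Q(2L\nu,5L)\times\R$. Call $\nu$ \emph{good} if $F_\nu$ occurs and
\[ |X-X^R|\le1/L\quad\text{on } Q(2L\nu,4L)\times[0,1]. \]
Paths and circuits of good sites are understood to take nearest-neighbour steps.

\begin{lemma}\label{lem:ren}
There are $\eps_0>0$ and $L_0$ such that, if $L\ge L_0$ and
$\P(F_\nu)\ge1-\eps_0$ for all $\nu$, then a.s.:
\begin{enumerate}
\item[(a)] every compact set is surrounded by a circuit of good sites;
\item[(b)] there is a path $(\nu_k)_{k\in\Z}$ of good sites, both coordinates of
which tend to $\pm\infty$ as $k\to\pm\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $n$ distinct sites. The events $F_\nu$ with $\nu$ in one residue class modulo
$6$ are independent. So $F_\nu$ fails at all $n$ sites with probability at most
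$\eps_0^{n/36}$.

Let $M_\nu$ be the supremum of $|X-X^R|$ on $Q(2L\nu,4L)\times[0,1]$. By Lemma
\ref{lem:reg}(c), $\E M_\nu\le CL^2e^{-cR}$. The covariance of $X-X^R$ between
$(x,t)$ and $(x',t')$ is nonnegative and at most $Ce^{-cR}$. It is also at most
$Ce^{-c|x-x'|}$, because $0\le p_\infty-p_R\le p_\infty$ and $q$ decays
exponentially. Hence it is at most $Ce^{-cR/2}e^{-c|x-x'|/2}$. It follows that the
sum of $M_\nu$ over our $n$ sites is a supremum of centered Gaussian variables of
variance at most $Cne^{-cR/2}$. Since $e^{-cR}$ decays faster than every power of
$L$, Borell's inequality gives $\P\{\sum M_\nu>n/L\}\le e^{-Ln}$ for large $L$.

If none of the $n$ sites is good, then one of the two requirements fails at half
of them or more. The probability of this is at most
$2^n(\eps_0^{n/72}+e^{-Ln/2})\le20^{-n}$, for suitable $\eps_0$ and $L_0$. There
are at most $Cn^28^n$ self-avoiding paths of $n$ sites that start in $Q(0,16n)$,
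when diagonal steps are allowed. By the Borel--Cantelli lemma and planar duality,
a.s.\ for all large $n$, every lattice rectangle in $Q(0,16n)$ whose sides have
length at least $n$ is crossed in both directions by good sites. This gives (a).

For large $k$, take a horizontal crossing of $[2^k,2^{k+2}]\times[2^k,2^{k+1}]$
and a vertical crossing of $[2^{k+1},2^{k+2}]\times[2^k,2^{k+2}]$. Consecutive
crossings meet, so we obtain a path of good sites whose coordinates both tend to
$+\infty$. Likewise there is one whose coordinates both tend to $-\infty$. A large
circuit joins the two, which gives (b).
\end{proof}

We shall apply this lemma to crossings of the two rectangles
\begin{equation}\label{rect}
2L\nu+[-3L,3L]\times[-L,L],\qquad 2L\nu+[-L,L]\times[-3L,3L].
\end{equation}
If $\nu$ and $\nu'$ are neighbours, the union of lengthwise crossings of their
four rectangles is path connected.

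\section{Crossing estimates in the plane}

The goal of this section is Proposition \ref{prop:sharp}. It says that a
polynomially small change of level makes long crossings very likely.

\begin{lemma}\label{lem:RSW}
There are $c_1>0$ and $0<\theta_0<1$, independent of $R$, such that:
\begin{enumerate}
\item[(a)] For every integer $n\ge1$, with probability at least $c_1$, the set
$\{f>0\}$ crosses lengthwise the rectangle $[-3n,3n]\times[n,3n]$ and its three
images under rotations by right angles. In that case it contains a circuit that
surrounds the interior of $Q(0,n)$.
\item[(b)] If $R<\infty$ and $d>0$, then $\{f>0\}$ contains a path from $Q(0,2R)$
to $\partial Q(0,d)$ with probability at most $C(R/d)^{\theta_0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A$ be the set of functions that are positive along some left-right crossing
of $Q(0,n)$. For $\eps>0$, apply Lemma \ref{lem:top}(a) to $\{f>-\eps\}$ and
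$\{f<0\}$. By symmetry, we get $\P\{f+\eps\in A\}+\P\{f\in A\}\ge1$. The function
$g=p_R*\one_{Q(0,n+1)}$ is at least $c=(\int_0^1q)^2$ on $Q(0,n)$. By \eqref{CM},
\[ \P\{f+\eps\in A\}\le\P\{f+\eps g/c\in A\}\to\P\{f\in A\}
\quad\text{as }\eps\to0. \]
Hence $\P\{f\in A\}\ge1/2$.

Declare an edge of $2^{-j}\Z^2$ open if $f>0$ on the whole edge. This percolation
has the symmetries of the lattice. It is positively associated, since Gaussian
variables with nonnegative correlations are associated \cite{P82}. If $f\in A$,
then for all large $j$ there is an open left-right crossing of $Q(0,n)$. Apply
Lemma \ref{lem:KT} and positive association, and let $j\to\infty$. This gives (a)
with $c_1=\psi(1/2)^4$.

For (b), apply (a) to $-f$ with $n=3R\cdot5^j$, $j\ge0$. These events are
independent, and each one with $3n<d$ rules out the path.
\end{proof}

\begin{proposition}\label{prop:sharp}
Let $\theta=\theta_0/2$ and $R=\lceil(\log L)^2\rceil$. As the integer $L$ tends
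to infinity,
\[ \P\big\{\{f>-L^{-\theta}\}\text{ crosses }[-3L,3L]\times[-L,L]
\text{ lengthwise}\big\}\to1. \]
\end{proposition}

\begin{proof}
Let $S$ be the rectangle. For $b\ge0$, let $A_b$ be the set of functions that
exceed $b$ along some bottom-top crossing of $S$, and put $P(b)=\P\{f\in A_b\}$. A
lengthwise crossing by $\{f<0\}$ excludes this event, so $P(b)\le1-c_1$. Let
$\mathscr V$ be the set of cells within distance $3R$ of $S$. On $S$ we have
$f=\sum_{V\in\mathscr V}f_V$, where the fields $f_V=p_R*(\one_Vw)$ are
independent. We apply Lemma \ref{lem:OSSS} to them.

Let $V^*$ be the union of a cell $V$ and its eight neighbours. To \emph{examine}
$V$ is to read $f_{V'}$ for all $V'\in\mathscr V$ contained in $V^*$. This reveals
$f$ on $V\cap S$. Choose a horizontal segment across $S$ at a uniformly
distributed height, and examine the cells that meet it. Then, for as long as
possible, examine a new cell containing a point that is joined to the segment by a
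path in $\{f>b\}\cap S$ lying in the cells already examined. At the end, every
path in $\{f>b\}\cap S$ that starts on the segment lies in examined cells. So we
know whether $f\in A_b$.

If $f_V$ is read, then $V^*$ meets the segment or is joined to it in $\{f>0\}$.
By Lemma \ref{lem:RSW}(b), this has probability at most $C(R/d)^{\theta_0}$, where
$d$ is the vertical distance from the centre of $V$ to the segment. Averaging over
the height, and using $\theta_0<1$, we obtain
\begin{equation}\label{osss}
c_1P(b)\le C(R/L)^{\theta_0}\sum_{V\in\mathscr V}\E[P_V(1-P_V)],
\qquad P_V=\P(f\in A_b\,|\,f_{V'},\,V'\ne V).
\end{equation}

We bound the sum as in \cite{DeM23}. Put $\chi_V=m_R^{-1}\one_{V^*}$ and
$g_V=p_R*\chi_V$. Then $g_V\ge0$, $g_V=1$ on $V+[0,R]^2$, and
$\sum_{V\in\mathscr V}g_V=9$ on $S$. The Cameron--Martin unit ball of $f_V$
consists of the functions $p_R*\chi$ with $\chi$ supported in $V$ and
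$\|\chi\|\le1$. These vanish outside $V+[0,R]^2$ and are bounded by $\|p_R\|\le1$,
so $|p_R*\chi|\le g_V$. Since $A_b$ is increasing, Lemma \ref{lem:iso} gives
\[ \P(f+\eps g_V\in A_b\,|\,f_{V'},\,V'\ne V)\ge\Phi(\Phi^{-1}(P_V)+\eps). \]
Subtract $P_V$, divide by $\eps$, take expectations and let $\eps\to0$. By
\eqref{CM}, Fatou's lemma and the inequality $\Phi'(\Phi^{-1}(p))\ge c\,p(1-p)$,
\[ \E[\one_{A_b}(f)\,w(\chi_V)]\ge c\,\E[P_V(1-P_V)]. \]
Again by \eqref{CM}, $P$ is differentiable and the sum over $V$ of the left-hand
sides equals $-9P'(b)$. Thus \eqref{osss} gives
$P'(b)\le-c(L/R)^{\theta_0}P(b)$, and so
\[ P(L^{-\theta}/2)\le\exp(-cL^{\theta}R^{-\theta_0})\to0. \]
By Lemma \ref{lem:top}(a), the set $\{f<L^{-\theta}\}$ crosses $S$ lengthwise with
probability tending to one. Finally, replace $f$ by $-f$.
\end{proof}

\section{Height estimates}

Fix a level $b\in\R$. Let $\mathcal C(y,\rho)$ be the set of points that are
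joined to $y$ by a path in $\{f>b\}\cap Q(y,\rho)$. We say that
$(y,\rho)$ is \emph{$H$-low} if $\mathcal C(y,\rho)$ meets $\partial Q(y,\rho)$
and $f\le b+H$ on $\mathcal C(y,\rho)$. We first treat a fixed starting point.

\begin{lemma}\label{lem:low}
For each $n\ge1$ there is $C_n$, independent of $b$ and $R$, such that for all
$y\in\R^2$, $0<\rho\le1$ and $H>0$,
\[ \P\{(y,\rho)\text{ is $H$-low}\}\le C_n(H\rho^{-\alpha})^n. \]
\end{lemma}

\begin{proof}
We may take $y=0$. By symmetry, at the cost of a factor $4$, we may consider only
the event $E$ that $\mathcal C(0,\rho)$ meets the right side of the square and
$f\le b+H$ on $\mathcal C(0,\rho)$. Use \eqref{split} with the strips
\[ V_i=[(i-1)\rho/n,\,i\rho/n]\times[-2,2],\qquad i=1,\dots,n. \]
As $q$ vanishes on $(-\infty,0]$, we have $g_i(x)=0$ for $x_1\le(i-1)\rho/n$. If
$x_1=i\rho/n$ and $|x_2|\le1$, then by Assumption \ref{a1}(a),
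\[ g_i(x)\ge(4\rho/n)^{-1/2}\int_0^{\rho/n}q\int_0^1q\ \ge\ \mu:=c(\rho/n)^\alpha. \]
Fix $f^\circ$, and let $T\subset\R^n$ be the Borel set of those $\xi$ for which
$E$ occurs.

Suppose that $\xi,\xi'\in T$ agree in their first $i-1$ coordinates and that
$\xi_i'>\xi_i$. Write $f$ and $f'$ for the corresponding functions. Take a path in
$\{f>b\}\cap Q(0,\rho)$ from $0$ to the right side, and stop it at its first point
$x$ with $x_1=i\rho/n$. The functions $g_{i+1},\dots,g_n$ vanish on the stopped
path, so there $f'-f=(\xi_i'-\xi_i)g_i\ge0$. Hence $x$ also belongs to the set
$\mathcal C(0,\rho)$ of $f'$. Since $\xi'\in T$,
\[ b+H\ge f'(x)>b+\mu(\xi_i'-\xi_i). \]
Thus, once the first $i-1$ coordinates of a point of $T$ are given, the $i$th is
confined to an interval of length $H/\mu$. By Fubini's theorem and induction, $T$
has Lebesgue measure at most $(H/\mu)^n$. The density of $\xi$ is at most $1$, and
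the lemma follows.
\end{proof}

The next proposition holds for all starting points at once, including those at
which $f$ is only slightly above $b$.

\begin{proposition}\label{prop:thin}
For each $A\ge1$ there is $C_A$, independent of $b$ and $R$, such that for
$0<h<1$,
\[ \P\{(y,1)\text{ is $h$-low for some }y\in Q(0,1)\}\le C_Ah^A. \]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:reg}(a), outside an event of probability $Ce^{-c/h^2}$ the
$\gamma$-H\"older seminorm of $f$ on $Q(0,2)$ is at most $1/h$. Assume this, and
let $(y,1)$ be $h$-low with $y\in Q(0,1)$. Since $f(y)>b$, there is a largest
$k\ge0$ such that, with $\rho=4^{-k}$, we have $f\le b+h\rho$ on
$\mathcal C(y,\rho)$. This set meets $\partial Q(y,\rho)$. By maximality of $k$,
there is $u\in\mathcal C(y,\rho/4)$ with $f(u)>b+h\rho/4$.

Put $r_k=(h^2\rho/4)^{1/\gamma}\le\rho/4$. Then $f>b$ on
$Q(u,r_k)\subset Q(y,\rho/2)$. Choose $z\in r_k\Z^2\cap Q(u,r_k)$. We have
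$z\in\mathcal C(y,\rho)$ and $Q(z,\rho/2)\subset Q(y,\rho)$. Therefore
$\mathcal C(z,\rho/2)$ is contained in $\mathcal C(y,\rho)$ and meets
$\partial Q(z,\rho/2)$. In other words, $(z,\rho/2)$ is $h\rho$-low.

For each $k$ there are at most $Cr_k^{-2}$ possible points $z$. By Lemma
\ref{lem:low}, the probability in question is at most
\[ Ce^{-c/h^2}+C_n'\sum_{k\ge0}(h^24^{-k})^{-2/\gamma}\big(h4^{-k(1-\alpha)}\big)^n. \]
It remains to choose $n$ with $n(1-\alpha)>2/\gamma$ and $n\ge A+4/\gamma$.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Let $\delta>0$ be small. With $\theta$ from Proposition \ref{prop:sharp} and
$\beta=\min\{\alpha,1-\alpha\}$, set
\[ L=\lceil\delta^{-2\alpha/\theta}\rceil,\qquad R=\lceil(\log L)^2\rceil,\qquad
m=\lceil(\log L)^{1/2}\rceil,\qquad U=(\log L)^{2/\beta}. \]
We shall use the planes at heights $t_i=\delta U^{1-i}$, $1\le i\le m$. Put
\[ s=\min_{1\le i\le m}D(t_i)^{1/2},\qquad b=s/8,\qquad h=\delta^{\alpha/2}. \]
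Since $U^m=\delta^{-o(1)}$, \eqref{Dlow} and Assumption \ref{a1}(b) give
$s=\delta^{\alpha+o(1)}$. As $L^{-\theta}\le\delta^{2\alpha}$ and $\theta<1/2$, we
have for small $\delta$
\begin{equation}\label{par}
2/L\le L^{-\theta}\le b,\qquad s\le h/2.
\end{equation}

We begin by showing that the increments to the different planes are nearly
independent. Let $d_0=\zeta_0$ and $d_i=D(t_i)^{-1/2}(\zeta_{t_i}-\zeta_0)$. These
are unit vectors, and
\begin{equation}\label{inc}
X^R(x,t_i)=f(x)+D(t_i)^{1/2}G_{d_i}(x),\qquad 1\le i\le m.
\end{equation}

\begin{lemma}\label{lem:GS}
For small $\delta$ there are orthonormal vectors $e_0=d_0,e_1,\dots,e_m$ with
$\|d_i-e_i\|\le1/\log L$ for all $i$.
\end{lemma}

\begin{proof}
For $i\ge1$ we have $|\langle d_0,d_i\rangle|=\frac12D(t_i)^{1/2}\le C\delta^\alpha$.
For $1\le i<j$, Assumption \ref{a1}(b) and \eqref{Dlow} give
\[ |\langle d_i,d_j\rangle|
=\frac{|D(t_j)+D(t_i)-D(t_i-t_j)|}{2D(t_i)^{1/2}D(t_j)^{1/2}}
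\le C\big((t_j/t_i)^\alpha+(t_j/t_i)^{1-\alpha}\big)\le CU^{-\beta}. \]
So all off-diagonal entries of the Gram matrix are at most
$\kappa=C(\log L)^{-2}$ in absolute value. As $m\kappa\le1/2$, its eigenvalues are
at least $1/2$. The projection of $d_i$ on the span of $d_0,\dots,d_{i-1}$
therefore has norm at most $(2m)^{1/2}\kappa$. The Gram--Schmidt process then
gives $\|d_i-e_i\|\le2(2m)^{1/2}\kappa\le1/\log L$.
\end{proof}

The fields $f,G_{e_1},\dots,G_{e_m}$ are independent and have the same law. Call
$z\in\Z^2$ \emph{raised} if $G_{e_i}\ge2$ on $Q(z,2)$ for some $1\le i\le m$. In
that case put $t(z)=t_i$ for the least such $i$, and $b(z)=b-s$. Otherwise put
$t(z)=0$ and $b(z)=b$.

We claim that
\begin{equation}\label{raised}
\P\{z\text{ is not raised}\}\le(1-c)^m.
\end{equation}
Indeed, by Lemma \ref{lem:reg}(a) there is a constant $M$ such that $f\ge-M$ on
$Q(z,2)$ with probability at least $1/2$. A constant multiple $\chi$ of
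$\one_{Q(z,3)}$ satisfies $p_R*\chi\ge M+2$ on $Q(z,2)$. By \eqref{CM} and the
Cauchy--Schwarz inequality,
$\P\{f\ge2\text{ on }Q(z,2)\}\ge\frac14e^{-\|\chi\|^2}$. Independence gives
\eqref{raised}.

Call a cell \emph{defective} if it meets $Q(z,2R)$ for some $z$ that is not
raised. Let $\mathcal G$ be the union of the other cells, and define the planar
field
\[ Z=f+s\,m_R^{-1}\,p_R*\one_{\mathcal G}. \]
Then $Z\le f+s$ everywhere, and $Z=f$ on $Q(z,2)$ if $z$ is not raised. Hence
\begin{equation}\label{Zf}
\{Z>b\}\cap Q(z,2)\subset\{f>b(z)\}\qquad\text{for every }z\in\Z^2.
\end{equation}
There are too many defective cells to be ignored, but they cost only a fixed
fraction of the gain $s$.

\begin{lemma}\label{lem:Z}
As $\delta\to0$, the probability that $\{Z>b\}$ crosses both rectangles
\eqref{rect} lengthwise tends to one, uniformly in $\nu$.
\end{lemma}

\begin{proof}
Let $\eta_V$ be the indicator that the cell $V$ is not defective. The family
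$(\eta_V)$ is independent of $f$. Each $\eta_V$ is determined by the noise within
planar distance $4R$ of $V$, so the family is $10$-dependent. By \eqref{raised},
$\P\{\eta_V=0\}\le CR^2(1-c)^m\to0$. By Lemma \ref{lem:LSS}, the family dominates
independent Bernoulli$(1/2)$ variables when $\delta$ is small.

Apply \eqref{split} to the cells within distance $R$ of one of the rectangles.
There are at most $CL^2$ of them. On that rectangle,
\[ Z=f^\circ+\sum_V(\xi_V+a\eta_V)g_V,\qquad a=sR/m_R,\qquad
a\sum_Vg_V=s, \]
where now $g_V=R^{-1}p_R*\one_V$. For small $\delta$ we have
$a\le\delta^{\alpha/2}\le1/2$. The crossing event is increasing in each
coefficient $\xi_V+a\eta_V$. For a lower bound we may therefore take the $\eta_V$
to be independent Bernoulli$(1/2)$ variables, independent of $f$. Then
\[ \P\{\xi_V+a\eta_V>u\}-\P\{\xi_V+a/4>u\}
=\frac12\int_{u-a}^{u-a/4}\Phi'-\frac12\int_{u-a/4}^u\Phi'. \]
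If $|u|\le1/(2a)$, then $\Phi'$ varies on $[u-a,u]$ by a factor of at most
$e^{a|u|+a^2}<3$. The first interval of integration is three times as long as the
second, so the difference is nonnegative. The quantile coupling thus gives
independent standard normal variables $\xi_V'$, independent of $f^\circ$, with
\[ \xi_V+a\eta_V\ge\xi_V'+a/4\qquad\text{whenever }|\xi_V'|\le1/(4a). \]
Outside an event of probability $CL^2e^{-c/a^2}\to0$, we then have $Z\ge f'+s/4$
on the rectangle, where $f'=f^\circ+\sum\xi_V'g_V$ has the law of $f$. In that case
$\{Z>b\}\supset\{f'>-b\}$ there. The lemma follows from \eqref{par} and
Proposition \ref{prop:sharp}.
\end{proof}

Next we turn planar paths in $\{Z>b\}$ into paths in the slab. Call $z\in\Z^2$
\emph{regular} if:
\begin{enumerate}
\item[(i)] $|G_{d_i}-G_{e_i}|\le1$ on $Q(z,2)$ for $1\le i\le m$;
\item[(ii)] $|X^R(x,t)-f(x)|\le h/2$ for $x\in Q(z,2)$ and $0\le t\le\delta$;
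\item[(iii)] for no $y\in Q(z,1)$ is $(y,1)$ $h$-low at level $b$ or at level
$b-s$.
\end{enumerate}
The field $G_{d_i}-G_{e_i}$ has the law of $\|d_i-e_i\|f$. Lemmas \ref{lem:reg}
and \ref{lem:GS} and Proposition \ref{prop:thin}, with $A$ large, therefore give
for small $\delta$
\begin{equation}\label{regular}
\P\{z\text{ is not regular}\}\le Cme^{-c(\log L)^2}+Ce^{-c\delta^{-\alpha}}
+2C_Ah^A\le L^{-3}.
\end{equation}

\begin{lemma}\label{lem:lift}
Let $\Gamma\subset\{Z>b\}$ be path connected, with diameter greater than $2$.
Suppose that all $z\in\Z^2$ within distance $1$ of $\Gamma$ are regular. Then any
two points of the form $(y,t(z))$, with $y\in\Gamma$, $z\in\Z^2$ and $|y-z|\le1$,
are joined by a path in $\{X^R>b\}\cap\Sigma_\delta$ whose projection stays within
distance $1$ of $\Gamma$.
\end{lemma}

\begin{proof}
For regular $z$, \eqref{inc} and (i) show that
\begin{equation}\label{up}
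X^R(x,t(z))>b\qquad\text{whenever }x\in Q(z,2)\text{ and }f(x)>b(z).
\end{equation}
By \eqref{Zf}, a path in $\Gamma\cap Q(z,1)$ can thus be followed at height
$t(z)$. Every path in $\Gamma$ splits into finitely many pieces, each contained in
some $Q(z,1)$. So it is enough to join $(y,t(z))$ to $(y,t(z'))$ when
$y\in\Gamma\cap Q(z,1)\cap Q(z',1)$.

Let $b'=\max\{b(z),b(z')\}$, and note that $Q(y,1)\subset Q(z,2)\cap Q(z',2)$. The
set $\Gamma$ contains a path in $Q(y,1)$ from $y$ to $\partial Q(y,1)$, and
$f>b'$ along it by \eqref{Zf}. By (iii), there is a path in
$\{f>b'\}\cap Q(y,1)$ from $y$ to a point $y'$ with $f(y')>b'+h$. By \eqref{up},
the copies of this path at heights $t(z)$ and $t(z')$ both lie in $\{X^R>b\}$. By
(ii) and \eqref{par},
\[ X^R(y',t)>b-s+h/2\ge b\qquad\text{for all }0\le t\le\delta. \]
We go from $y$ to $y'$ at height $t(z)$, move vertically, and return to $y$ at
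height $t(z')$.
\end{proof}

We can now prove part (a). Let $F_\nu$ be the event that $\{Z>b\}$ crosses both
rectangles \eqref{rect} lengthwise and that all $z\in\Z^2\cap Q(2L\nu,3L+1)$ are
regular. It is determined by the noise within planar distance $3L+10R\le5L$ of
$2L\nu$. By Lemma \ref{lem:Z} and \eqref{regular}, $\P(F_\nu)\to1$ as
$\delta\to0$, uniformly in $\nu$. So for small $\delta$, Lemma \ref{lem:ren}(b)
provides a path $(\nu_k)$ of good sites.

For each $k$, choose lengthwise crossings of the two rectangles of $\nu_k$, a
point $y_k$ on one of them, and $z_k\in\Z^2$ with $|y_k-z_k|\le1$. Apply Lemma
\ref{lem:lift} to the union of the four crossings that belong to $\nu_k$ and
$\nu_{k+1}$. We obtain a path in $\{X^R>b\}\cap\Sigma_\delta$ from $(y_k,t(z_k))$
to $(y_{k+1},t(z_{k+1}))$, with projection in
$Q(2L\nu_k,4L)\cup Q(2L\nu_{k+1},4L)$. Since both sites are good,
$X>b-1/L\ge b/2$ along it. Concatenating these paths proves (a), with
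$\ell(\delta)=s/16$.

For part (b), let $F_\nu$ instead be the event that $\{f<L^{-\theta}\}$ crosses
both rectangles \eqref{rect} lengthwise and that
\[ |X^R(x,t)-f(x)|\le\delta^\alpha\log L\qquad
\text{for }x\in Q(2L\nu,3L),\ 0\le t\le\delta. \]
By Proposition \ref{prop:sharp}, applied to $-f$, and Lemma \ref{lem:reg}(b),
$\P(F_\nu)\to1$. Following the crossings along a circuit of good sites gives a
planar circuit that stays within distance $6L$ of the lattice circuit scaled by
$2L$. By Lemma \ref{lem:ren}(a), every compact set in the plane is therefore
surrounded by a circuit $\Gamma$ such that
\[ X<L^{-\theta}+\delta^\alpha\log L+1/L\le K\delta^\alpha\log(1/\delta)
\qquad\text{on }\Gamma\times[0,\delta]. \]
Here $K$ depends only on $q$. Part (b) follows. \qed

\section{Proof of Theorem \ref{thm2}}

First let $N=2$. Then $X$ has the law of $f$ with $R=\infty$. By Lemma
\ref{lem:RSW}(a), with probability at least $c_1$ there are infinitely many $n$
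for which $\{X>0\}$ contains a circuit surrounding the interior of $Q(0,n)$. Thus
the event that every compact set is surrounded by a circuit in $\{X>0\}$ has
positive probability. This event is invariant under translations. The field $X$ is
ergodic, since its covariance tends to zero, so the event has probability one. The
same applies to $-X$. Every level set avoids $\{X>0\}$ or avoids $\{X<0\}$, so its
components are bounded. They are also closed, which proves (a).

Part (b) follows from the next proposition, with $M=-\infty$ and $\varphi$
constant. For $-\infty\le M<\infty$, put
$\Sigma^M_\delta=\{x\in\Sigma_\delta:x_1,x_2\ge M\}$.

\begin{proposition}\label{prop:sep}
Let $N\ge3$ and $\delta>0$. There is $\ell_0>0$ such that a.s.\ the following
holds. For every $M$ and every continuous
$\varphi:\Sigma^M_\delta\to[-\ell_0,\ell_0]$, the set
$\{x\in\Sigma^M_\delta:X(x)=\varphi(x)\}$ has a component $\Lambda$ on which
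$\min\{x_1,x_2\}$ is unbounded above. If $M=-\infty$, then $\Lambda$ can be chosen
so that, in addition, $\max\{x_1,x_2\}$ is unbounded below on it.
\end{proposition}

\begin{proof}
The restriction of $X$ to $\R^3\times\{0\}^{N-3}$ has the law of the field with
$N=3$. Apply Theorem \ref{thm1}(a) to $X$ and to $-X$, in a thinner slab if
necessary. We obtain $\ell_0>0$ and two paths $\pi^+$ and $\pi^-$ in
$\Sigma_\delta$, along which $X>\ell_0$ and $X<-\ell_0$ respectively. If $M$ is
finite, keep only terminal parts of these paths that lie in $\Sigma^M_\delta$.

The closed set $\{X=\varphi\}$ separates a point of $\pi^+$ from a point of
$\pi^-$ in the convex set $\Sigma^M_\delta$. By Lemma \ref{lem:top}(b), so does
one of its components, say $\Lambda$. Both paths avoid $\Lambda$, so they lie in
different components of $\Sigma^M_\delta\setminus\Lambda$. For every $M'>M$, the
connected set $\Sigma^{M'}_\delta$ meets both paths, and hence it meets $\Lambda$.
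If $M=-\infty$, the same argument applies to
$\{x\in\Sigma_\delta:x_1,x_2\le M'\}$.
\end{proof}

\section{Examples}

\subsection{The Brownian sheet}
Let $v$ have covariance \eqref{cov}. Its Lamperti transform
\begin{equation}\label{lamp}
X(x)=e^{-\alpha(x_1+\dots+x_N)}\,v(e^{x_1},\dots,e^{x_N})
\end{equation}
is stationary, with covariance $\prod_jk(x_j-x_j')$, where
\[ k(t)=\cosh(\alpha t)-\tfrac12\big(2\sinh(|t|/2)\big)^{2\alpha}. \]
For $\alpha=1/2$ we get $k(t)=e^{-|t|/2}$, and $X$ is the Ornstein--Uhlenbeck
sheet. It has the form \eqref{X} with $q(y)=e^{-y/2}\one_{\{y>0\}}$ and
$D(t)=2(1-e^{-t/2})$. Assumption \ref{a1} clearly holds.

\subsection{Fractional Brownian sheets}

\begin{lemma}\label{lem:fbs}
For every $0<\alpha<1$, the field \eqref{lamp} has the law of a field \eqref{X}
that satisfies Assumption \ref{a1}.
\end{lemma}

\begin{proof}
We may assume that $\alpha\ne1/2$. Fractional Brownian motion can be written as
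$\int_0^tK_\alpha(t,r)\,dB_r$, where $B$ is a Brownian motion
\cite[Section 5.1.3]{N06}. The kernel $K_\alpha$ is homogeneous of degree
$\alpha-1/2$. For $0<r<1$ and a constant $c_\alpha>0$, it is given by
\[ K_\alpha(1,r)=c_\alpha r^{\frac12-\alpha}
\int_r^1(u-r)^{\alpha-\frac32}u^{\alpha-\frac12}\,du \]
if $\alpha>1/2$, and by
\[ K_\alpha(1,r)=c_\alpha r^{\frac12-\alpha}\Big[(1-r)^{\alpha-\frac12}
+(\tfrac12-\alpha)\int_r^1(u-r)^{\alpha-\frac12}u^{\alpha-\frac32}\,du\Big] \]
if $\alpha<1/2$. Put $q(y)=e^{-y/2}K_\alpha(1,e^{-y})$ for $y>0$, and $q(y)=0$
otherwise. An exponential change of variable shows that
$\int q(y+t)q(y)\,dy=k(t)$. So \eqref{X} and \eqref{lamp} have the same
covariance, and $\int q^2=1$.

Both formulas are positive. They give $K_\alpha(1,r)\ge c(1-r)^{\alpha-1/2}$ for
$e^{-1}\le r<1$, and $K_\alpha(1,r)\le Cr^{-|\alpha-1/2|}$ for $0<r\le e^{-1}$.
This proves Assumption \ref{a1}(a). Finally,
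\[ D(t)=2-2k(t)=\big(2\sinh(t/2)\big)^{2\alpha}-2(\cosh(\alpha t)-1) \]
satisfies $D(t)\le Ct^{2\alpha}$ and $|D'(t)|\le Ct^{2\alpha-1}$ on $(0,1]$. This
proves Assumption \ref{a1}(b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The map $x\mapsto(e^{x_1},\dots,e^{x_N})$ is a homeomorphism from $\R^N$ onto
$(0,\infty)^N$, and by \eqref{lamp} it carries the sign of $X$ to the sign of $v$.

Let $N=2$. By Lemma \ref{lem:fbs} and Theorem \ref{thm2}(a), a.s.\ every point of
$(0,\infty)^2$ is surrounded by circuits in $\{v>0\}$ and in $\{v<0\}$. Every
level set avoids one of these two sets. So each contour is confined to a compact
subset of $(0,\infty)^2$, and, being relatively closed, is compact. The same
circuits separate every point of the open quadrant from the half-axes. This proves
(a).

Let $N\ge3$ and take $\delta=1$ in Proposition \ref{prop:sep}. The level set
$\{v=\lambda\}$ corresponds to $\{X=\varphi\}$, where
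$\varphi(x)=\lambda e^{-\alpha(x_1+\dots+x_N)}$. For any $\lambda$ we have
$|\varphi|\le\ell_0$ on $\Sigma_1^M$ once $M$ is large. The image of the component
$\Lambda$ given by the proposition is then an unbounded connected subset of
$\{v=\lambda\}$. For $\lambda=0$ we may take $M=-\infty$. The image of $\Lambda$
then also contains points with $\tau_1$ and $\tau_2$ arbitrarily small and all
other coordinates in $[1,e]$. Its closure therefore meets the boundary of
$(0,\infty)^N$. This proves (b).
\end{proof}

\end{document}
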